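# Quantum Massey Products and Deformation Classes of Symplectic Forms

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

This paper shows that a secondary product defined by pseudoholomorphic curves can distinguish closed simply connected symplectic manifolds on which all the primary products agree.

Two symplectic manifolds $(X,\Omega)$ and $(X',\Omega')$ are *deformation equivalent* if there is a diffeomorphism $f:X\to X'$ such that $f^*\Omega'$ is joined to $\Omega$ by a path of symplectic forms. The classical invariant of this relation is the homotopy class of a tame almost complex structure. The invariants that come from counting curves are collected in the Gromov-Witten classes
$$I_{g,n,A}:H^*(X;\mathbb Q)^{\otimes n}\to H^*(\overline M_{g,n};\mathbb Q),\qquad A\in H_2(X;\mathbb Z);$$
see [KM] and [FO]. Their counterparts in Floer theory are the operations of Betz and Råde [BR] and of Piunikhin, Salamon and Schwarz [PSS]. Since these operations come from chain maps, they have secondary operations as well. The first is the symplectic Massey product of [BR] §4.4.8 and [Fu]. It is natural to ask whether such products can tell apart deformation classes that topology and the Gromov-Witten classes cannot.

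Theorem 5.2.1, our main result, states that *there is a closed simply connected 8-manifold $X$ with infinitely many symplectic forms that have homotopic almost complex structures and identical Gromov-Witten classes in every genus, with descendants, and of which no two are deformation equivalent.* As $X$ is simply connected, nothing is gained by passing to covers or local coefficients. The manifold $X$ is formal, so its ordinary real Massey products vanish. The forms are distinguished by a quantum Massey product.

The examples are blow-ups $X_k$ of an octic hypersurface $Y\subset\mathbb{CP}^5$ along symplectic 4-manifolds $(Z,\omega_k)$. The classes $[\omega_k]$ are related by automorphisms of the ring $H^*(Z)$ that do not respect Massey products. The proof has three parts.

The first part concerns the moduli space of spheres in the class $e$ of an exceptional line. For suitable classes $a,c\in H^3$ and $h\in H^2$ it defines a number $\mu(a,h,a;c)$. Numbers of this kind can jump when a sphere breaks. Theorem 2.2.4 shows that no jump occurs along any path of symplectic forms, because the volume confines the symplectic class to a sector in which every decomposition of $e$ contains a sphere of negative index. Theorem 4.1.1 computes the resulting invariant of $X_k$ to be $4(1+k^2)$.

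The second part is Theorem 4.2.1, which states that the Gromov-Witten classes of $X_k$ do not depend on $k$. We prove it by forcing every curve either into an exceptional line or into one ruled surface whose neighborhood does not depend on $k$.

The third part is Proposition 5.1.2, which states that the $X_k$ have only finitely many diffeomorphism types.

Inequivalent symplectic forms have been detected by Chern classes, as in [Sm], and by Gromov-Witten invariants, as in [R] and [IP]; see the survey [Sa]. We know of no published example with the properties in Theorem 5.2.1. The closest earlier work is that of McDuff [M2] and of Smith and Ward [SW]. They use secondary invariants of a moduli space of spheres to find cohomologous forms that are deformation equivalent but not isotopic. Our number $\mu$ is an invariant of the same general type. What is new is that it survives all deformations. Quantum Massey products have been applied to symplectomorphisms by Rubin-Blaier [RB].

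Blowing up along a center that fails the Lefschetz property goes back to [M1]. The triple Massey products of the center survive in the topology of the blow-up if the complex codimension is at least four; see [BT], [RT] and [C]. We work in complex codimension two, where the topology loses them and the exceptional lines retain them. The device that localizes the curves in $Z$ is due to Lee and Parker [LP].

Our examples are not monotone, so the construction in [BR] does not apply to them. We define the Massey product directly with differential forms, and we neither prove nor use a comparison with a product on Floer chains. Virtual classes enter only in §4.2.

## §2. A Massey Product for Families of Spheres

**2.1. The number $\mu(a,h,a;c)$.** Let $X$ be a closed manifold and let $e\in H_2(X;\mathbb Z)$. A *family of spheres in the class $e$* consists of a compact oriented manifold $\mathcal M$, possibly with boundary, an oriented $S^2$-bundle $\pi:\mathcal C\to\mathcal M$, and a smooth map $\mathrm{ev}:\mathcal C\to X$ under which each fiber represents $e$. We write
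$$\tau=\pi_*\mathrm{ev}^*$$
for pull-back followed by integration over the fiber. This operator lowers the degree of a form by two and commutes with $d$. In this subsection cohomology has real coefficients.

Let $h\in H^2(X)$ and $a\in H^3(X)$ satisfy
$$h(e)=0,\qquad h\cup a=0.$$
Choose closed forms $\mathbf h$ and $\mathbf a$ that represent them, and a 4-form $\mathbf u$ with $d\mathbf u=\mathbf h\wedge\mathbf a$. By the Gysin sequence, $\pi^*$ is bijective on $H^1$, and it maps $H^2(\mathcal M)$ injectively onto the classes that vanish on the fibers. Hence we can write
$$\mathrm{ev}^*\mathbf h=\pi^*\eta+d\lambda$$
with $\eta$ closed. Put
$$\alpha=\tau\mathbf a,\qquad u=\tau\mathbf u-\pi_*(\lambda\wedge\mathrm{ev}^*\mathbf a).\tag{2.1}$$
Then $du=\eta\wedge\alpha$. As $\alpha$ is a closed 1-form, $u\wedge\alpha$ is closed.

**Lemma 2.1.1.** *Modulo $\tau(H^4(X))\cup\tau a$, the class $[u\wedge\alpha]\in H^3(\mathcal M)$ depends only on $h$ and $a$.*

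*Proof.* Any two sets of choices are related by the following four changes.

- Add a closed form $\mathbf v$ to $\mathbf u$. This adds $\tau\mathbf v\wedge\alpha$ to $u\wedge\alpha$.
- Replace $(\eta,\lambda)$ by $(\eta+d\vartheta,\ \lambda-\pi^*\vartheta+df)$. This adds $\vartheta\wedge\alpha-d\pi_*(f\,\mathrm{ev}^*\mathbf a)$ to $u$, and so adds an exact form to $u\wedge\alpha$.
- Replace $(\mathbf h,\mathbf u,\lambda)$ by $(\mathbf h+d\vartheta,\ \mathbf u+\vartheta\wedge\mathbf a,\ \lambda+\mathrm{ev}^*\vartheta)$. This does not change $u$.
- Replace $(\mathbf a,\mathbf u)$ by $(\mathbf a+d\mathbf b,\ \mathbf u+\mathbf h\wedge\mathbf b)$, and put $f=\tau\mathbf b$. This adds $df$ to $\alpha$ and $f\eta+d\pi_*(\lambda\wedge\mathrm{ev}^*\mathbf b)$ to $u$. The change in $u\wedge\alpha$ is exact, since
$$(u+f\eta)\wedge(\alpha+df)-u\wedge\alpha=d\bigl(fu+\tfrac12f^2\eta\bigr).\qquad\square$$

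**Definition 2.1.2.** *Let $\mathcal M$ be closed and of dimension four. A class $c\in H^3(X)$ is admissible for $a$ if*
$$\int_{\mathcal M}\tau v\cup\tau a\cup\tau c=0\qquad\text{for all }v\in H^4(X).\tag{2.2}$$
*For admissible $c$ we set*
$$\mu(a,h,a;c)=\int_{\mathcal M}[u\wedge\alpha]\cup\tau c.$$

By Lemma 2.1.1 this number is independent of the choices.

**Proposition 2.1.3.** *Cobordant families have the same admissible classes and the same numbers $\mu(a,h,a;c)$.*

*Proof.* Choose $\eta$ and $\lambda$ over the cobordism and apply Stokes' theorem. $\square$

**Remark 2.1.4.** If $\mathcal M$ is a moduli space of pseudoholomorphic spheres, then the integral in (2.2) is a three-point Gromov-Witten invariant. Since $h(e)=0$, the quantum product $a*h$ has neither a classical term nor a term in the class $e$. By Poincaré duality, $\mu(a,h,a;\,\cdot\,)$ is an element of the cohomology of $X$ modulo the terms of $a*H^4(X)$ in the class $e$. It thus plays the role of the term in the class $e$ of the Massey product $\langle a,h,a\rangle$.

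**2.2. The moduli spaces $\mathcal M(J)$.** We use only the transversality and compactness theorems for simple spheres in [MS] Chapters 3 and 5.

**Assumption 2.2.1.** *The symplectic manifold $(X,\Omega)$ is closed, simply connected and of dimension eight. There is a basis $h,E$ of $H^2(X;\mathbb Z)$ such that*
$$c_1(X)=-2h-E,\qquad\int_X(2h-E)^4<0,$$
*and such that $[\Omega]$ lies in the sector*
$$\mathcal S=\{xh-yE:\ x>2y>0\}.$$

Let $e\in H_2(X;\mathbb Z)$ be the class with $h(e)=0$ and $E(e)=-1$. It is primitive, so every pseudoholomorphic sphere in this class is simple, and $c_1(e)=1$. All symplectic forms in this subsection belong to the path component of $\Omega$.

**Definition 2.2.2.** *A tame almost complex structure $J$ is good if every unmarked $J$-holomorphic stable map of genus zero in the class $e$ has smooth domain and is regular.*

For good $J$ the unparametrized spheres in the class $e$ form a closed oriented manifold $\mathcal M(J)$ of dimension $2+2c_1(e)=4$. With its universal curve it is a family of spheres.

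**Proposition 2.2.3.** *Let $\Omega_t$, $0\le t\le1$, be a path of symplectic forms with classes in $\mathcal S$. For each $t$ the good structures are dense among the $\Omega_t$-tame ones. If $J_0$ and $J_1$ are good and tamed by $\Omega_0$ and $\Omega_1$ respectively, then the families $\mathcal M(J_0)$ and $\mathcal M(J_1)$ are cobordant.*

*Proof.* Let $J$ be tamed by a form in the class $xh-yE\in\mathcal S$. Suppose that there is a stable map of genus zero in the class $e$ with reducible domain. It has at least two nonconstant components. Let $A_i$ be the classes of the underlying simple spheres, so that $e=\sum m_iA_i$ with $m_i\ge1$. Put $d_i=h(A_i)$ and $n_i=-E(A_i)$. The area of $e$ is $y$, so
$$0<xd_i+yn_i<y.$$
As $n_i$ is an integer, no $d_i$ is zero. As $\sum m_id_i=0$, some $d_i$ is positive. For this $i$ we have $n_i<1-x/y<-1$, and hence
$$c_1(A_i)=-2d_i+n_i\le-4.$$

Simple spheres in a class $A$ have expected dimension $2+2c_1(A)$. Thus spheres with $c_1\le-4$ do not exist for generic $J$. Nor do they exist at interior points of a generic path of $\Omega_t$-tame structures from $J_0$ to $J_1$. It follows that a generic $J$ is good, and that the parametrized moduli space for a generic path is a compact oriented cobordism. $\square$

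**Theorem 2.2.4.** *Suppose that $\int_{\mathcal M(J)}\tau w\ne0$ for some good $\Omega$-tame $J$ and some $w\in H^6(X)$. Let $\Omega'$ be any symplectic form in the path component of $\Omega$. Then the following hold.*

- *The class $[\Omega']$ lies in $\mathcal S$.*
- *Every $\Omega'$-tame structure has a stable map of genus zero in the class $e$.*
- *If $J'$ is good and $\Omega'$-tame, then $\mathcal M(J')$ and $\mathcal M(J)$ have the same admissible classes and the same numbers $\mu$.*

*Proof.* Let $\Omega_t$ be a path that starts at $\Omega$, and suppose that its class first leaves $\mathcal S$ at $t=t_0$. Write $[\Omega_{t_0}]=xh-yE$. The volume is positive, so Assumption 2.2.1 rules out $x=2y$. Hence $y=0$.

Taming is an open condition. So for $t$ slightly less than $t_0$ there is a good structure that is tamed by both $\Omega_t$ and $\Omega_{t_0}$. By Prop. 2.2.3 the integral of $\tau w$ over its moduli space is nonzero. There is therefore a pseudoholomorphic sphere in the class $e$, and $y=\Omega_{t_0}(e)>0$. This contradiction proves the first statement.

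The third statement now follows from Prop. 2.2.3 and Prop. 2.1.3. Moreover $\mathcal M(J')$ is nonempty for every good $J'$. The second statement follows by density and Gromov compactness. $\square$

## §3. The Blow-Ups

**3.1. The center $Z$.** Let $\Sigma$ be the surface of genus two obtained from an L-shaped union of three unit squares by identifying opposite sides. The form $dz=dx+i\,dy$ is holomorphic on $\Sigma$ and has a single zero $o$, of order two. The surface decomposes into two horizontal cylinders, of circumferences $\ell_1=2$ and $\ell_2=1$. Their cores are part of a basis of $H_1(\Sigma;\mathbb Z)$.

Let $C_i$ be a closed horizontal subcylinder in the interior of the $i$-th cylinder. Let $F_i(y)$ be a function on $C_i$ that is 0 near the bottom and 1 near the top. Define a diffeomorphism $\phi$ of $\Sigma$ by
$$\phi(x,y)=(x+\ell_iF_i(y),\,y)\quad\text{on }C_i,$$
and by the identity elsewhere. It is a product of two disjoint Dehn twists.

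Let $\alpha_i=dF_i$, extended by zero. Choose closed 1-forms $\beta_1,\beta_2$ with integral periods such that $\beta_i=\delta_{ij}\,dx/\ell_j$ on $C_j$. Then
$$\phi^*\alpha_i=\alpha_i,\qquad\phi^*\beta_i=\beta_i+\alpha_i,\qquad\alpha_1\wedge\alpha_2=0,\qquad\int_\Sigma\beta_i\wedge\alpha_j=\delta_{ij}.$$
These four forms give a basis of $H^1(\Sigma;\mathbb Z)$. Let $\nu$ be an area form of total area one that is a constant multiple of $dx\wedge dy$ on each $C_i$. It is invariant under $\phi$.

Let $M$ be the quotient of $\Sigma\times\mathbb R$ by $(q,s)\mapsto(\phi(q),s-1)$. The forms $ds$, $dy$, $\alpha_i$ and $\nu$ descend to $M$. So do
$$\hat\beta_i=\beta_i+s\alpha_i,\qquad\theta=dz+s(\ell_1\alpha_1+\ell_2\alpha_2).$$
We have
$$d\hat\beta_i=ds\wedge\alpha_i,\tag{3.1}$$
so $\rho_i=ds\wedge\hat\beta_i$ is closed.

By the Wang sequence, $H^*(M;\mathbb Z)$ is torsion free and $ds,\alpha_1,\alpha_2$ is a basis of $H^1$. The dual basis of $H^2$ is $\nu,\rho_1,\rho_2$. By (3.1), every product of two classes of degree one is zero.

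Let $Z=M\times\mathbb R/\mathbb Z$, with coordinate $t$ on the second factor. For each integer $k\ge0$ put
$$\omega_k=4\,(ds\wedge dt+\nu+k\rho_1+\rho_2).$$
Then $\omega_k^2=32\,ds\wedge dt\wedge\nu$, so $\omega_k$ is an integral symplectic form. The manifold $Z$ is aspherical. The point $o$ sweeps out a torus $T\subset Z$, which is Poincaré dual to $\nu$ and has $\omega_k(T)=4$.

Define an automorphism $\chi_k$ of $H^*(M;\mathbb Z)$ by
$$\chi_k\alpha_1=\alpha_1-k\alpha_2,\qquad\chi_k\rho_2=\rho_2+k\rho_1,$$
with the other basis elements fixed. It preserves the pairing of $H^1$ with $H^2$, so it is a ring automorphism. Extend it to $H^*(Z;\mathbb Z)$ by $\chi_k\,dt=dt$. Since $\alpha_2$ and $\rho_1$ vanish on $T$, we obtain the following.

**Lemma 3.1.1.** *The ring automorphism $\chi_k$ sends $[\omega_0]$ to $[\omega_k]$ and fixes $[\nu]$ and $H^4(Z)$. For every $\gamma\in H^*(Z)$, the classes $\gamma$ and $\chi_k\gamma$ have the same restriction to $T$.*

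**3.2. Curves in $Z$.** For $r>0$ put $d\zeta=ds+ir\,dt$. Let $J_r$ be the almost complex structure on $Z$ whose $(1,0)$-forms are spanned by $d\zeta$ and $\theta$ away from $T$. Near $T$ we have $\theta=dz$, so $J_r$ extends over $T$ as a product complex structure.

Write a tangent vector $v$ as the sum of a combination of $\partial_s,\partial_t$ and a vector $v'$ tangent to $\Sigma$. Then
$$(ds\wedge dt+\nu)(v,J_rv)=r^{-1}|d\zeta(v)|^2+|v'|^2,\qquad|\rho_i(v,J_rv)|\le C\,|d\zeta(v)|\,|v'|,$$
for a norm $|v'|$ and a constant $C$ that do not depend on $r$. Hence any given $\omega_k$ tames $J_r$ for all small $r$.

The $(2,0)$-form $d\zeta\wedge\theta$ vanishes exactly along $T$, to order two. So the canonical class of $(Z,\omega_k)$ is $K=2[\nu]$, and
$$K^2=0,\qquad K\cdot\omega_k=8,\qquad\omega_k^2=32,\qquad c_2(Z)=0.\tag{3.2}$$

The next argument is that of Lee and Parker [LP].

**Lemma 3.2.1.** *Given $k$, $g$ and $d$, there is an almost complex structure $J$ on $Z$, tamed by both $\omega_0$ and $\omega_k$, for which $T$ is holomorphic and the following holds. Every nonconstant $J$-curve with smooth connected domain of genus at most $g$, and with $\omega_0$-area or $\omega_k$-area at most $d$, has image $T$.*

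*Proof.* Fix $r$ such that both forms tame $J_r$. The form
$$\sigma=\mathrm{Re}(d\zeta\wedge\theta)=ds\wedge\mathrm{Re}\,\theta-r\,dt\wedge dy$$
is closed, its zero set is $T$, and it pulls back to zero on every $J_r$-curve. Choose a Hermitian metric for $J_r$, with fundamental form $\kappa$. The forms $\kappa$ and $\sigma$ are self-dual and pointwise orthogonal.

For $\delta>0$, let $J^\delta$ be the orthogonal almost complex structure whose fundamental form $\kappa^\delta$ is a positive multiple of $\kappa+\delta\sigma$. It equals $J_r$ along $T$ and tends to $J_r$ as $\delta\to0$. For a unit vector $v$,
$$\sigma(v,J^\delta v)=\tfrac12\langle\sigma,\kappa^\delta\rangle,$$
which is a positive multiple of $\delta|\sigma|^2$. Thus $\sigma$ has positive integral over every nonconstant $J^\delta$-curve that is not contained in $T$.

Suppose that such curves, of bounded genus and area, exist for a sequence $\delta\to0$. By Gromov compactness, along a subsequence their homology class is constant and is represented by a $J_r$-holomorphic stable map. The closed form $\sigma$ has integral zero on that class, which is a contradiction. So we may take $J=J^\delta$ with $\delta$ small. $\square$

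**3.3. The embeddings $\iota_k$.** Let $Y\subset\mathbb{CP}^5$ be a smooth hypersurface of degree 8, with a Kähler form $\omega_Y$ in the hyperplane class $h$. It is simply connected, its cohomology is torsion free and lies in even degrees, and
$$\int_Yh^4=8,\qquad c_1(Y)=-2h,\qquad c_2(Y)=31h^2.$$

By the decomposition theorem of Kulkarni and Wood [KW], $Y$ has many copies of $S^4\times S^4$ as connected summands. We use two. Choose a class $z_0$ in the first with $z_0^2=848$, and put
$$z=4h^2+z_0.$$
Then $z\cdot h^2=32$ and $z^2=976$. Let $Y_0\subset Y$ be the open set obtained by removing the second summand. We also regard $z$ as a class in $H_4(Y_0;\mathbb Z)$.

We need Gromov's h-principle [G] in the form of [EM] Thm. 12.1.1. *Let $f$ be a smooth embedding, of codimension at least four, of a closed symplectic manifold in a symplectic manifold. Suppose that $f$ preserves the symplectic class, and that $df$ is homotopic through injective bundle maps to a bundle map that preserves the symplectic forms. Then $f$ is isotopic to a symplectic embedding.*

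**Proposition 3.3.1.** *For every $k$ there is an embedding $\iota_k:Z\to Y_0$ with $\iota_k^*\omega_Y=\omega_k$ and $\iota_{k*}[Z]=z$. Its normal bundle $N_k$ has*
$$c_1(N_k)=K-2[\omega_k],\qquad c_2(N_k)=976.\tag{3.3}$$

*Proof.* By the Lefschetz hyperplane theorem, the map $Y_0\to\mathbb{CP}^\infty$ that classifies $h$ is 4-connected. Hence there is a map $f:Z\to Y_0$ with $f^*h=[\omega_k]$. By the relative Hurewicz theorem, the image of $\pi_4(Y_0)$ in $H_4(Y_0)$ is the kernel of $h^2$. The class $z-f_*[Z]$ lies in this kernel. After changing $f$ on a ball we may therefore assume that $f_*[Z]=z$.

Since $U(4)/U(2)$ is 4-connected, $f$ is covered by a bundle map $TZ\to TY$ that preserves the symplectic forms. Its cokernel $N$ has $c(N)\,c(Z)=f^*c(Y)$. By (3.2),
$$c_1(N)=K-2[\omega_k],\qquad c_2(N)=31\,\omega_k^2+K\cdot(K-2\omega_k)=976.$$

By the Smale-Hirsch theorem, this bundle map is homotopic through injective bundle maps to the differential of an immersion. The algebraic number of double points of the immersion is $\frac12(z^2-c_2(N))=0$. As $Z$ is connected and $Y_0$ is simply connected, the Whitney trick gives a regular homotopy to an embedding. Now apply the h-principle. $\square$

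**3.4. The manifolds $X_k$.** Let $b:X_k\to Y$ be the blow-up along $\iota_k(Z)$. It is simply connected, and it has $S^4\times S^4$ as a connected summand. Let $i:E=\mathbb P(N_k)\to X_k$ be the exceptional divisor. We also write $E$ for its dual class. A neighborhood of $E$ is identified with a neighborhood of the zero section of $\mathcal O(-1)\to\mathbb P(N_k)$. We write $p$ for the projection to $Z$ of $E$ and of this neighborhood. The fibers of $E\to Z$ will be called *lines*. They represent a class $e$ with $h(e)=0$ and $E(e)=-1$.

Let $J$ be an $\omega_k$-tame structure on $Z$ and let $\nabla$ be a unitary connection on $N_k$. They define an almost complex structure on the total space of $N_k$, for which the projection is holomorphic. This structure lifts to $\mathcal O(-1)$, and it is tamed by $\omega_Y$ on a small closed disk bundle. Let $U\subset X_k$ be the preimage of that disk bundle. An almost complex structure on $X_k$ is *adapted to $(J,\nabla)$* if it is given by this construction on $U$ and is the lift of an $\omega_Y$-tame structure on $Y$.

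Fix a closed 2-form $\Xi$ on $X_k$, in the class $-E$, that is positive on the lines. Put
$$\Omega_{k,\epsilon}=b^*\omega_Y+\epsilon\,\Xi.$$
For an adapted structure, $b^*\omega_Y$ is nonnegative on complex tangent lines, and it vanishes only on those tangent to the fibers of $E\to Z$. There $\Xi$ is positive. By compactness, $\Omega_{k,\epsilon}$ tames the structure for all small $\epsilon>0$. From now on $X_k$ carries the forms $\Omega_{k,\epsilon}$ with $\epsilon$ small. They lie in one path component.

For $\gamma\in H^*(Z)$ write $E\gamma=i_*p^*\gamma$. The standard description of the cohomology of a blow-up, see [M1] and [GP], gives
$$H^*(X_k;\mathbb Z)=H^*(Y;\mathbb Z)\oplus E\,H^{*-2}(Z;\mathbb Z).$$
In particular there is no torsion. For $y\in H^*(Y)$ the products are
$$y\cdot E\gamma=E(\iota_k^*y\cdot\gamma),\qquad E\gamma\cdot E\gamma'=E\bigl(c_1(N_k)\gamma\gamma'\bigr)-\iota_{k*}(\gamma\gamma').\tag{3.4}$$
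With $\xi=c_1(\mathcal O(1))$, the restrictions to $E$ are
$$i^*y=p^*\iota_k^*y,\qquad i^*(E\gamma)=-\xi\,p^*\gamma.\tag{3.5}$$

**Lemma 3.4.1.** *The map $G_k:H^*(X_0;\mathbb Z)\to H^*(X_k;\mathbb Z)$ given by $G_k(y+E\gamma)=y+E\chi_k\gamma$ is a ring isomorphism. It preserves $h$, $E$, the orientation and the Chern classes.*

*Proof.* By Lemma 3.1.1 and Prop. 3.3.1, $\iota_k^*=\chi_k\iota_0^*$. By duality, $\iota_{k*}\chi_k=\iota_{0*}$. Moreover $\chi_k$ fixes $c(Z)$ and sends $c(N_0)$ to $c(N_k)$. So $G_k$ respects (3.4). It respects the Chern classes by the blow-up formula [GP], which expresses $c(X_k)-b^*c(Y)$ as $i_*$ of a universal polynomial in $\xi$, $c(N_k)$ and $c(Z)$. $\square$

**Lemma 3.4.2.** *The manifold $X_k$ satisfies Assumption 2.2.1.*

*Proof.* We have $c_1(X_k)=c_1(Y)-E=-2h-E$ and $[\Omega_{k,\epsilon}]=h-\epsilon E\in\mathcal S$. By (3.2), (3.3) and (3.4),
$$h^4=8,\qquad h^3E=0,\qquad h^2E^2=-32,$$
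$$hE^3=-\omega_k\cdot c_1(N_k)=56,\qquad E^4=c_2(N_k)-c_1(N_k)^2=880.$$
Hence $(2h-E)^4=128-768-448+880=-208$. $\square$

**3.5. Curves in $X_k$.** We take $J$ such that $T$ is holomorphic. By (3.3) the bundle $N_k|_T$ has degree $-8$. We choose $\nabla$ so that the holomorphic bundle $N_k|_T$ is a sum of two line bundles of degree $-4$. Let $E_T$ be the part of $E$ that lies over $T$.

**Lemma 3.5.1.** *For a generic structure adapted to $(J,\nabla)$, every nonconstant curve $f$ with smooth connected domain lies in $U$. If $p\circ f$ is constant, then $f$ covers a line. If $p\circ f$ has image $T$, then $f$ lies in $E_T$.*

*Proof.* We may assume that $f$ is simple. If it leaves $U$, then it has an injective point in the region where the structure can be perturbed freely. For a generic structure its index is therefore nonnegative.

Let $g$ be its genus and $A$ its class. Since $b\circ f$ is nonconstant, $h(A)\ge1$. By positivity of intersections, $E(A)\ge0$. So the index is
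$$2(1-g)-4h(A)-2E(A)\le-2,$$
a contradiction.

Thus $f$ lies in $U$, and $b\circ f$ is a holomorphic section of $(p\circ f)^*N_k$. If $p\circ f$ is constant, then this section is constant, and it is zero because $f$ is not constant. If $p\circ f$ has image $T$, then the bundle is a sum of line bundles of negative degree, and the section is again zero. $\square$

**Proposition 3.5.2.** *For a generic adapted structure, every nonconstant sphere covers a line. The structure is good, and its family of spheres in the class $e$ is $p:E\to Z$. For this family $\tau y=0$ and $\tau(E\gamma)=-\gamma$.*

*Proof.* As $Z$ is aspherical, it contains no nonconstant $J$-sphere. So the first statement follows from Lemma 3.5.1.

Along a line, $TX_k$ is filtered with quotients $\mathcal O(2)$, $\mathcal O(-1)$ and $\mathcal O^2$. The linearized operator respects this filtration and induces the standard $\bar\partial$-operators on the quotients. These are surjective, so the lines are regular. The formulas for $\tau$ follow from (3.5). $\square$

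## §4. Secondary and Primary Products

**4.1. The Massey products of $X_k$.** We compute $\mu$ for the family of Prop. 3.5.2.

**Theorem 4.1.1.** *The classes in $H^3(X_k;\mathbb Z)$ that annihilate $H^2(X_k;\mathbb Z)$ form an infinite cyclic group. Let $a$ be a generator. As $c$ ranges over the integral classes admissible for $a$, the numbers $\mu(a,h,a;c)$ form the subgroup*
$$4(1+k^2)\,\mathbb Z\subset\mathbb R.$$

*Proof.* Every class in $H^3(X_k;\mathbb Z)$ is $E\gamma$ for a unique
$$\gamma=\gamma_0\,ds+\gamma_1\alpha_1+\gamma_2\alpha_2+\gamma_3\,dt,\qquad\gamma_j\in\mathbb Z.$$
By (3.3) and (3.4), $E\gamma$ annihilates $h$ and $E$ if and only if $K\gamma=0$ and $[\omega_k]\gamma=0$. The first condition says that $\gamma_0=\gamma_3=0$. The second then says that $k\gamma_1+\gamma_2=0$. So the group is generated by $a=-E\alpha$, where
$$\alpha=\alpha_1-k\alpha_2.$$
The sign of $a$ does not affect $\mu$.

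The map $\tau:H^4(X_k)\to H^2(Z)$ is onto. Hence $c=E\gamma$ is admissible if and only if $[\alpha\wedge\gamma]=0$. This holds if and only if $\gamma_3=0$.

In (2.1) take $\mathbf h=b^*\omega_Y$, $\eta=\omega_k$ and $\lambda=0$. Take $\mathbf a=-\Phi\wedge p^*\alpha$, where $\Phi$ is a Thom form of $E$ supported in $U$. Then $\tau\mathbf a=\alpha$, and $u$ is a primitive of $\omega_k\wedge\alpha$ on $Z$. Since $\alpha\wedge\gamma$ is exact, every primitive of $\omega_k\wedge\alpha$ gives the same value of $\int_Zu\wedge\alpha\wedge\gamma$. So we may compute with an explicit one.

We have
$$\omega_k\wedge\alpha=4\,ds\wedge dt\wedge\alpha+4\,(k\rho_1+\rho_2)\wedge\alpha.$$
Put $\hat\beta=\hat\beta_1-k\hat\beta_2$. By (3.1) the first term is $d(4\,dt\wedge\hat\beta)$. The second is a 3-form on $M$ with integral zero, so it is $du'$ for a 2-form $u'$ on $M$. The form $u'\wedge\alpha\wedge\gamma$ is a 4-form on $M$ and vanishes. Also $\alpha\wedge\gamma=\gamma_0\,\alpha\wedge ds$. Therefore
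$$\begin{aligned}\mu(a,h,a;E\gamma)&=\pm4\gamma_0\int_Zdt\wedge\hat\beta\wedge\alpha\wedge ds\\&=\pm4\gamma_0\int_\Sigma(\beta_1-k\beta_2)\wedge(\alpha_1-k\alpha_2)=\pm4(1+k^2)\gamma_0.\qquad\square\end{aligned}$$

**Theorem 4.1.2.** *If $k\ne l$, then $X_k$ and $X_l$ are not deformation equivalent.*

*Proof.* Let $\tilde J$ be a generic adapted structure on $X_l$, tamed by $\Omega_{l,\epsilon}$. Suppose that $f:X_k\to X_l$ is a diffeomorphism such that $f^*\Omega_{l,\epsilon}$ lies in the path component of the forms on $X_k$.

By Lemma 3.4.2 and Prop. 3.5.2, Theorem 2.2.4 applies to $X_k$, with $w=E\gamma$ for a generator $\gamma$ of $H^4(Z)$. So $f^*\tilde J$ has a stable map of genus zero in the class $e$. By Prop. 3.5.2 for $X_l$, the class $f_*e$ is a positive multiple of $e$. It is primitive, so $f_*e=e$.

It follows that $f^*h=\pm h$ and that $f^*\tilde J$ is good. Also $f^*a=\pm a$, since $a$ is determined up to sign by the cohomology ring. By Theorem 2.2.4 the two subgroups given by Theorem 4.1.1 coincide. Hence $k=l$. $\square$

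**4.2. The Gromov-Witten classes of $X_k$.** Let $\overline{\mathcal M}_{g,n}(X,A)$ be the space of stable maps for a tame almost complex structure, and let $\psi_j$ be its cotangent line classes. The Gromov-Witten classes with descendants are the push-forwards to $\overline M_{g,n}$ of
$$\prod_j\psi_j^{m_j}\,\mathrm{ev}_j^*y_j\ \cap\ [\overline{\mathcal M}_{g,n}(X,A)]^{\mathrm{vir}},\qquad y_j\in H^*(X;\mathbb Q).$$
If $2g-2+n\le0$, we push forward to a point. We use three standard properties of the virtual class. For its construction see [FO] and [HS], and for the fiberwise and equivariant versions see [LO] and [Hi]. We write $\mathbb E$ for the Hodge bundle.

- *Invariance.* The Gromov-Witten classes can be computed with any tame structure, and they are constant along paths of symplectic forms.
- *Locality.* The virtual class depends only on the almost complex structure in a neighborhood of the union of the images of the stable maps.
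- *Maps to fibers.* Let a compact group $G$ act holomorphically on a complex manifold $F$. Suppose that a neighborhood of the images is an open subset of an associated bundle $P\times_GF\to W$, where $W$ is almost complex, with the structure defined by a connection. Suppose that all the stable maps lie in fibers, so that the moduli space is $P\times_G\overline{\mathcal M}(F)$. Then the virtual class is the cap product of the Euler class of $\mathbb E^*\otimes TW$ with the class induced over $W$ by the equivariant virtual class of $\overline{\mathcal M}(F)$.

In the last statement, $\mathbb E^*\otimes TW$ is the cokernel of the linearized operator in the directions of the base. When $F$ is a point, the statement is the formula for constant maps in [KM].

We identify $H_2(X_0)$ with $H_2(X_k)$ by means of the values of $h$ and $E$.

**Theorem 4.2.1.** *For all $g$, $n$ and $A$, the isomorphism $G_k$ carries the Gromov-Witten classes of $X_0$, with descendants, to those of $X_k$.*

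*Proof.* Let $d=h(A)$. Choose $J$ on $Z$ as in Lemma 3.2.1. The bundles $N_0$ and $N_k$ have the same degree on $T$, so they are isomorphic over a tubular neighborhood $V$ of $T$. Choose connections as in §3.5 that agree over $V$, and generic adapted structures on $X_0$ and $X_k$. Then there is a diffeomorphism $\Psi$ between neighborhoods of $E_T$ in $X_0$ and in $X_k$ that covers the identity of $V$ and intertwines the almost complex structures.

Let $j$ be $0$ or $k$. By Lemma 3.5.1, each nonconstant component of a stable map to $X_j$ lies in $U$. It projects to a $J$-curve in $Z$, whose $\omega_j$-area is the value of $h$ on the component. In particular, both moduli spaces are empty unless $d>0$ or $A=me$ with $m\ge0$.

*The case $A=0$:* The virtual class is dual to the Euler class of $\mathbb E^*\otimes TX_j$ on $\overline M_{g,n}\times X_j$. The claim follows from Lemma 3.4.1.

*The case $A=me$, $m\ge1$:* Every stable map covers a line. Apply the formula for maps to fibers, with $W=Z$, $G=U(2)$, and $F$ the blow-up of $\mathbb C^2$ at the origin. The evaluation map factors through the $n$-fold fiber product $E^{[n]}$ of $E$ over $Z$.

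Cap the virtual class with a monomial in the cotangent line classes, and push it forward to $\overline M_{g,n}\times E^{[n]}$. The result is dual to a polynomial in $\xi_1,\dots,\xi_n$ and the Chern classes of $N_j$ and $Z$, with coefficients in $H^*(\overline M_{g,n};\mathbb Q)$. This polynomial comes from the equivariant theory of $F$, so it does not depend on $j$. The insertions restrict to $E$ by (3.5). The claim follows, because $\chi_k$ preserves the integral over $Z$, fixes $c(Z)$, sends $c(N_0)$ to $c(N_k)$, and satisfies $\iota_k^*=\chi_k\iota_0^*$.

*The case $d>0$:* By Lemma 3.2.1, each component of a stable map projects to a point or onto $T$. At least one projects onto $T$. As the domain is connected, the whole curve projects into $T$. By Lemma 3.5.1 it lies in $E_T$.

By (3.5) and Lemma 3.1.1,
$$\Psi^*\bigl((G_ky)|_{E_T}\bigr)=y|_{E_T}\qquad\text{for all }y\in H^*(X_0).\tag{4.1}$$
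Applied to $h$ and $E$, this shows that $\Psi$ identifies the two moduli spaces of stable maps in the class $A$. The identification preserves the maps to $\overline M_{g,n}$ and the cotangent line classes. It preserves the virtual classes by locality, and it preserves the insertions by (4.1). $\square$

## §5. Diffeomorphisms

**5.1. The smooth types of the $X_k$.** We first record that there are no relations among classes of degree two in degree four.

**Lemma 5.1.1.** *The classes $h^2$, $hE$ and $E^2$ are linearly independent in $H^4(X_k;\mathbb Q)$. The manifold $X_k$ is formal.*

*Proof.* By (3.4), $hE=E[\omega_k]$ and $E^2=E(K-2[\omega_k])-z$. The classes $K$ and $[\omega_k]$ are independent, and the first statement follows.

Hence all generators of degree at most three in the minimal model of $X_k$ are closed, so $X_k$ is 3-formal. By the theorem of Fernández and Muñoz [FM], a closed oriented 3-formal manifold of dimension eight is formal. $\square$

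We use Theorem D of Kreck [K] in dimension eight. Let $B\to BO$ be a fibration that is injective on $\pi_4$ and bijective on the higher homotopy groups. A *normal 3-smoothing* of a manifold is a 4-connected lift to $B$ of its stable normal bundle. *Two closed simply connected 8-manifolds with the same Euler characteristic and with bordant normal 3-smoothings in $B$ are diffeomorphic, provided that one of them has $S^4\times S^4$ as a connected summand.*

**Proposition 5.1.2.** *The manifolds $X_k$ have only finitely many diffeomorphism types.*

*Proof.* Let
$$B_0=K(\mathbb Z^2,2)\times K(\mathbb Z^4,3)\times B\mathrm{Spin}.$$
Map $B_0$ to $BO$ by the sum of the universal spin bundle and the complex line bundle given by the second generator of $H^2(K(\mathbb Z^2,2))$. Since $w_2(X_k)$ is the reduction of $E$, the stable normal bundle of $X_k$ lifts to $B_0$. On the first two factors we define the lift by $h$, $E$, and the image under $G_k$ of a fixed basis of $H^3(X_0;\mathbb Z)$.

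This lift is an isomorphism on homology in degrees at most three. The group $H_4(B_0;\mathbb Z)$ is free. Its dual has a basis consisting of three quadratic monomials and the class $p_1/2$ of the spin bundle. The pull-backs of these four classes correspond under $G_k$, by Lemma 3.4.1 and the absence of torsion. Hence the quotient
$$\Gamma=H_4(B_0;\mathbb Z)/\operatorname{im}H_4(X_k;\mathbb Z)$$
does not depend on $k$. By the relative Hurewicz theorem, $\Gamma=\pi_4(B_0,X_k)$.

The quotient map defines a class in $H^4(B_0;\Gamma)=\mathrm{Hom}(H_4(B_0),\Gamma)$. Let $B$ be the homotopy fiber of the corresponding map $B_0\to K(\Gamma,4)$. It is the next stage of the Moore-Postnikov tower of each map $X_k\to B_0$. So each $X_k$ has a 4-connected lift to $B$. The map $B\to BO$ is injective on $\pi_4$ and bijective on the higher homotopy groups. Thus all the $X_k$ have normal 3-smoothings in the same fibration $B$.

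The space $\Gamma\otimes\mathbb Q$ is dual to the kernel of $H^4(B_0;\mathbb Q)\to H^4(X_k;\mathbb Q)$. By Lemma 5.1.1 this kernel has dimension at most one. So the fiber of $B\to B_0$ is rationally a point or a 3-sphere. In the second case the Euler class is a nonzero polynomial in the even generators of the free algebra $H^*(B_0;\mathbb Q)$, and is not a zero divisor. In both cases $H^*(B_0;\mathbb Q)\to H^*(B;\mathbb Q)$ is onto.

By Lemma 3.4.1, all the $X_k$ therefore define the same class in $H_8(B;\mathbb Q)$. This space is the rationalization of the bordism group $\Omega_8(B)$, which is finitely generated. So the $X_k$ define only finitely many elements of $\Omega_8(B)$. They have the same Euler characteristic, and each has a summand $S^4\times S^4$. Kreck's theorem completes the proof. $\square$

**5.2. Symplectic forms on one manifold.** We need one consequence of Sullivan's Theorems 10.3, 12.7 and 13.3 in [Su]. *Let $X$ be a closed simply connected formal manifold of dimension at least six. In the group of automorphisms of the graded ring $H^*(X;\mathbb Z)$ that fix the rational Pontryagin classes, those induced by diffeomorphisms form a subgroup of finite index.*

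**Theorem 5.2.1.** *There is a closed, simply connected, formal 8-manifold $X$ with an infinite sequence of symplectic forms $\Omega_1,\Omega_2,\dots$ that has the following properties.*

- *The tame almost complex structures of the forms $\Omega_i$ are all homotopic.*
- *For every $g$, $n$ and $A\in H_2(X;\mathbb Z)$, the Gromov-Witten classes of $(X,\Omega_i)$, with arbitrary insertions and descendants, are independent of $i$.*
- *If $i\ne j$, then there is no diffeomorphism $f$ of $X$ for which $f^*\Omega_j$ is joined to $\Omega_i$ by a path of symplectic forms.*

*Any finite number of these forms can be deformed so that they become cohomologous.*

*Proof.* By Prop. 5.1.2 there are an infinite set $S$ of indices, an element $k_0\in S$, and diffeomorphisms
$$f_k:X\to X_k\qquad(k\in S),$$
where $X=X_{k_0}$. The manifold $X$ is formal by Lemma 5.1.1.

The automorphisms $f_k^*G_kG_{k_0}^{-1}$ of $H^*(X;\mathbb Z)$ fix the Pontryagin classes. By Sullivan's theorem, infinitely many of them lie in a single coset of the subgroup induced by diffeomorphisms. We shrink $S$ accordingly and compose each $f_k$ with a diffeomorphism of $X$. We may then assume that
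$$G=f_k^*G_k:H^*(X_0;\mathbb Z)\to H^*(X;\mathbb Z)$$
does not depend on $k\in S$.

Consider the forms $f_k^*\Omega_{k,\epsilon_k}$, with each $\epsilon_k$ small. By Lemma 3.4.1 they have the same orientation and the same Chern classes. By Theorem 4.2.1 they have the same Gromov-Witten classes. By Theorem 4.1.2 no two are deformation equivalent. Their cohomology classes are $G(h-\epsilon_kE)$, and for finitely many $k$ we can take the $\epsilon_k$ equal.

It remains to compare the almost complex structures. Up to homotopy they are sections of a bundle with fiber $SO(8)/U(4)$. This fiber is simply connected and has
$$\pi_2=\mathbb Z,\qquad\pi_3=\pi_4=\pi_5=0,\qquad\pi_6=\mathbb Z,$$
and its group $\pi_8$ is finite.

The first obstruction to a homotopy between two sections lies in $H^2(X;\mathbb Z)$, and a nonzero multiple of it is the difference of their classes $c_1$. If it vanishes, then the next obstruction lies in $H^6(X;\mathbb Z)$, and a nonzero multiple of it is the difference of their classes $c_3$. Both vanish, since the Chern classes agree and the cohomology is torsion free. The group $H^7(X;\pi_7)$ is zero, and $H^8(X;\pi_8)$ is finite.

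So only finitely many homotopy classes of almost complex structures occur. We pass once more to an infinite subset of $S$. $\square$
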